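\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\H}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\artanh}{artanh}

\title{Large cells of critical Poisson hyperplane percolation\\ in hyperbolic space are Brownian trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
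\maketitle

\begin{abstract}
B\"uhler, Gusakova and Recke proved that the zero cell of the Poisson hyperplane tessellation of $\H^d$ is almost surely bounded at the critical intensity. We show that it reaches distance $R$ with probability asymptotic to $\kappa_d/R$, with an explicit constant, in every dimension $d\ge2$. The corresponding formula holds throughout the near-critical regime and gives the exact slope of the percolation probability. We also identify the scaling limit of the cell in the whole critical window. In particular, we find the exact asymptotics of the volume tail at criticality, and we show that a critical cell conditioned to be large converges to the Brownian continuum random tree in the Gromov--Hausdorff--Prokhorov topology.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and let $\mu$ be the isometry-invariant measure on the space of totally geodesic hyperplanes of $\H^d$. By the Crofton formula, it can be normalized so that
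\begin{equation}\label{crofton}
\mu(\{H: H\cap[x,y]\ne\varnothing\})=\dist(x,y),\qquad x,y\in\H^d.
\end{equation}
Let $\xi_\gamma$ be a Poisson process with intensity measure $\gamma\mu$. The components of the complement of its hyperplanes are open convex sets, called {\bf cells}. The {\bf zero cell} $\C=\C_\gamma$ is the one containing a fixed origin $o$. Write $|x|=\dist(o,x)$, $B_r=\{|x|\le r\}$ and $S_r=\{|x|=r\}$. We measure the size of $\C$ by
\[
\rho:=\sup_{x\in\C}|x|,\qquad V:=\vol(\C),\qquad Z_r:=\mathcal H^{d-1}(\C\cap S_r).
\]
The {\bf critical intensity} is $\gamma_c=d-1$: the probability $\P(\rho=\infty)$ is positive for $\gamma<\gamma_c$ and zero for $\gamma>\gamma_c$, see \cite{GKT22}. The main theorem of B\"uhler, Gusakova and Recke \cite{BGR} says that it is also zero at $\gamma_c$. This leaves open how large the critical cell is and what it looks like. We answer both questions.

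Put $\eps:=\gamma-\gamma_c$. (For other normalizations of $\mu$, read $\eps=(d-1)(\gamma/\gamma_c-1)$.) With $\omega_j=2\pi^{j/2}/\Gamma(j/2)$, let
\[
a:=2^{1-d}\omega_d,\qquad b:=\omega_{d-1},\qquad
\kappa=\kappa_d:=\frac{2a}{b}=\frac{\sqrt\pi\,\Gamma(\frac{d-1}2)}{2^{d-2}\,\Gamma(\frac d2)},\qquad
L(r):=\int_0^re^{-\eps u}\dd u .
\]
For example, $\kappa_2=\pi$ and $\kappa_3=1$.

\begin{theorem}[Radius of the zero cell]\label{thm:radius}
Let $d\ge2$. As $R\to\infty$ and $\gamma\to\gamma_c$, with no condition on the relative speed,
\begin{equation}\label{main}
\P(\rho>R)\sim q(R):=\kappa\Big(\int_0^Re^{\eps u}\dd u\Big)^{-1},
\end{equation}
and, conditionally on $\rho>R$, the variable $2Z_R/(bL(R))$ converges in law to a standard exponential variable. In particular,
\[
\P(\rho>R)\sim\frac{\kappa_d}R\quad\text{at }\gamma=\gamma_c,
\qquad\qquad
\P(\rho=\infty)\sim\kappa_d(\gamma_c-\gamma)\quad\text{as }\gamma\uparrow\gamma_c .
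\]
\end{theorem}

To describe the shape of the cell, let $\mathbb X$ be the space of rooted compact metric spaces carrying a finite measure, with the Gromov--Hausdorff--Prokhorov (GHP) topology \cite{ADH}. Its {\bf trivial element} is a single point with zero mass. For $h\in(0,\infty]$ consider
\[
X_R^h:=\Big(\overline\C\cap B_{hR},\ \frac{\dist}R,\ o,\ \frac{4\vol}{bR^2}\Big).
\]
An excursion $e\colon[0,\sigma]\to[0,\infty)$ codes a real tree $\mathcal T_e\in\mathbb X$. It is the quotient of $[0,\sigma]$ by the pseudometric $e(s)+e(t)-2\min_{[s,t]}e$, rooted at $0$ and equipped with the image of Lebesgue measure. Let $\N_\lambda^h$ be the excursion measure away from $0$ of Brownian motion on $[0,h]$ with drift $-\lambda/2$, reflected at $h$ if $h<\infty$. We normalize it by
\begin{equation}\label{norm}
\N_\lambda^h(\sup e\ge r)=\Big(\int_0^re^{\lambda u}\dd u\Big)^{-1},\qquad 0<r\le h.
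\end{equation}
Thus $\N_0^\infty$ is It\^o's measure of positive Brownian excursions.

\begin{theorem}[Scaling limit in the critical window]\label{thm:crt}
Let $d\ge2$, $R\to\infty$ and $(\gamma-\gamma_c)R\to\lambda\in\R$. For every $h\in(0,\infty)$ and every bounded continuous $\Psi\colon\mathbb X\to\R$ that vanishes near the trivial element,
\[
R\,\E[\Psi(X_R^h)]\longrightarrow\kappa\,\N_\lambda^h[\Psi(\mathcal T_e)].
\]
If $\gamma\ge\gamma_c$ along the sequence, this also holds for $h=\infty$.
\end{theorem}

Aldous' {\bf continuum random tree} (CRT) is $\mathcal T_{2\mathbf e}$, where $\mathbf e$ is a Brownian excursion of duration one \cite{Ald}.

\begin{corollary}[Large critical cells]\label{cor:vol}
Let $d\ge2$ and $\gamma=\gamma_c$. As $v\to\infty$,
\[
\P(V>v)\sim\kappa\sqrt{\frac{b}{2\pi v}} .
\]
Conditionally on $V>v$, or on $v<V\le cv$ for a fixed $c>1$, the space $(\overline\C,\sqrt{b/V}\dist,o,\vol/V)$ converges in law to the CRT in the GHP topology.
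\end{corollary}

For instance, $\P(V>v)\sim\sqrt{\pi/v}$ in $\H^2$ and $\P(V>v)\sim1/\sqrt v$ in $\H^3$.

\medskip
{\bf\noindent Typical cell and Kendall's problem.}
Kendall's problem asks for the shape of large cells. For isotropic Poisson hyperplanes in $\R^d$, a zero cell of large volume is nearly a ball \cite{HRS}. Corollary~\ref{cor:vol} answers the question for the critical hyperbolic tessellation, and the answer carries over to the typical cell $\C^{\rm typ}$. Recall that
\begin{equation}\label{typ}
\E f(\C^{\rm typ})=D^{-1}\,\E[f(\C)/V]
\end{equation}
for isometry-invariant $f\ge0$, where $D\in(0,\infty)$ is the cell intensity. See \cite{GKT26} for this identity and for an explicit formula for $D$.

\begin{corollary}[Typical cell]\label{cor:typ}
At $\gamma=\gamma_c$ we have $\P(\vol(\C^{\rm typ})>v)\sim\frac{\kappa}{3D}\sqrt{b/(2\pi)}\;v^{-3/2}$. The convergence to the CRT in Corollary~\ref{cor:vol} holds for $\C^{\rm typ}$ as well, in the sense of unrooted spaces.
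\end{corollary}

{\bf\noindent Historical remarks.}
In the plane, boundedness at criticality is due to Porret-Blanc \cite{PB}; see also \cite{BJST}. Tykesson and Calka \cite{TC} obtained the order $1/R$ for $d=2$, up to multiplicative constants. The proof in \cite{BGR} covers all dimensions, but it proceeds by contradiction through encounter points and gives no rate.

For related Euclidean covering models, extinction at criticality was proved by Broman, Jonasson and Tykesson \cite{BJT}. Zhou \cite{Zhou} recently established Shepp's criterion for balls on tori of any dimension. His survival bound is of the kind that yields the order $1/R$ in critical models, but it loses a constant factor.

B\"uhler and Th\"ale \cite{BT} showed that $\E[\vol(\C\cap B_R)^2]$ has order $R^3$ at $\gamma_c$. They also computed $\E[V^2]$ for $\gamma>\gamma_c$ and pointed out that the resulting exponents are mean-field. Proposition~\ref{prop:vol} below gives the asymptotics of all truncated moments, for example $\E[\vol(\C\cap B_R)^2]\sim abR^3/3$ at $\gamma_c$. Gusakova, Kabluchko and Th\"ale \cite{GKT26} showed that the critical typical cell has finite mean volume and infinite second moment, which Corollary~\ref{cor:typ} sharpens. To our knowledge, the asymptotics and the limit laws stated above are new in every dimension, including $d=2$. A CRT limit is known for critical percolation on hyperbolic half-planar triangulations \cite{AC}.

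Several ideas in the proofs are borrowed. Deriving a sharp survival probability from moment asymptotics and a bound on small populations follows van der Hofstad and Holmes \cite{HH}, and the recursion over scales is modelled on Kozma and Nachmias \cite{KN}. Counting the small boxes met by an uncovered set is also the starting point of \cite{BJT,Zhou}. For the scaling limit we use the method of moments for metric measure spaces (cf.~\cite{FR}), the lower mass bound of Athreya, L\"ohr and Winter \cite{ALW}, and Le Gall's computation of the marginals of the Brownian tree \cite{LG}. The new ingredients are Lemmas~\ref{lem:branch}, \ref{lem:small} and \ref{lem:mass}, which replace the branching property that the cell lacks. We do not use the theorem of \cite{BGR}.

\medskip
{\bf\noindent Organization.}
Section~\ref{sec:prelim} contains the hyperbolic geometry that we need. Theorem~\ref{thm:radius} is proved in Section~\ref{sec:radius}. Theorem~\ref{thm:crt} and the two corollaries are proved in Section~\ref{sec:crt}.

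\section{Preliminaries}\label{sec:prelim}

We write $n=d-1$ and assume throughout that $|\eps|\le1/2$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d$, and $C_k$ may also depend on $k$. The open ball with centre $x$ and radius $r$ is $B(x,r)$. Integrals over $S_r$ are taken with respect to surface measure.

\subsection{Hyperplanes meeting two sets}

Let $\phi(u)$ be the $\mu$-measure of the set of hyperplanes meeting a ball of radius $\artanh(1/\cosh(u/2))$. The function $\phi$ is finite and non-increasing on $(0,\infty)$, and it tends to $0$ at infinity. Hence $c_0:=\sup\{u>0:u\le\phi(u)\}$ is finite.

\begin{lemma}\label{lem:geom}
\begin{itemize}
\item[{\rm(i)}] Let $K$ be closed and convex, and let $y$ be the point of $K$ nearest to $x$. A hyperplane meeting both $K$ and $[y,x]$ meets $B(y,1)$.
\item[{\rm(ii)}] The hyperplanes meeting two compact convex sets at distance $u>0$ have measure at most $\phi(u)$.
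\item[{\rm(iii)}] If $[x,y]$ meets $B(w,r)$, then so does every hyperplane meeting both $[x,w]$ and $[w,y]$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the Klein model, in which geodesics are straight and a point of norm $s$ has distance $\artanh s$ from the centre.

(i) Put $y$ at the centre. A point of $K$ and a point of $[y,x]$ have non-positive scalar product. Their Euclidean midpoint therefore has norm at most $1/\sqrt2<\tanh1$.

(ii) Put the midpoint of a shortest connection at the centre, with the connection along the first axis. The two sets then lie in $\{x_1\ge\tanh(u/2)\}$ and $\{x_1\le-\tanh(u/2)\}$. A segment joining them crosses $\{x_1=0\}$ at a point of norm less than $1/\cosh(u/2)$.

(iii) If the hyperplane misses $w$, then $[x,y]$ lies in the closed half-space not containing $w$. So the hyperplane meets $[w,z]$ for any $z\in[x,y]\cap B(w,r)$.
\end{proof}

\subsection{Gromov products}

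Let $\W_x$ be the set of hyperplanes meeting $[o,x]$. By \eqref{crofton}, $\mu(\W_x)=|x|$ and $\mu(\W_x\triangle\W_y)=\dist(x,y)$. Therefore
\[
\mu(\W_x\cap\W_y)=\tfrac12\big(|x|+|y|-\dist(x,y)\big)=:(x|y),
\]
the Gromov product of $x$ and $y$.

\begin{lemma}\label{lem:four}
Let $x,y,z\in\H^d$.
\begin{itemize}
\item[{\rm(i)}] If $|(x|z)-(y|z)|>c_0$, then $|(x|y)-(x|z)\wedge(y|z)|\le c_0$.
\item[{\rm(ii)}] Let $u=(x|z)\vee(y|z)-(x|y)$. The measure of $(\W_x\cap\W_y)\setminus\W_z$ is at most $c_0$ if $u\ge0$, and at most $\phi(u)$ if $u>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\alpha_z=\mu((\W_x\cap\W_y)\setminus\W_z)$ and define $\alpha_x,\alpha_y$ symmetrically. The products $(x|y),(y|z),(x|z)$ exceed $\alpha_z,\alpha_x,\alpha_y$ by the same amount $\mu(\W_x\cap\W_y\cap\W_z)$.

Up to a null set, the hyperplanes counted by $\alpha_y$ separate $[x,z]$ from $[o,y]$. By \eqref{crofton}, these segments are at distance at least $\alpha_y$. The hyperplanes counted by $\alpha_z$ meet both segments. So $\alpha_z\le\phi(\alpha_y)$ whenever $\alpha_y>0$, and the same holds for every other pair of indices. In particular, $0<\alpha_z\le\alpha_y$ implies $\alpha_z\le\phi(\alpha_z)$. The two smallest of the three $\alpha$'s are thus at most $c_0$. Both claims follow.
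\end{proof}

\begin{lemma}\label{lem:area}
Let $r>0$ and $|x'|=r'$. Let $\nu$ be the image of surface measure on $S_r$ under $x\mapsto(x|x')$. Then $\nu([t,\infty))\le Ce^{n(r-t)}$ for $t\ge0$. On $[m,r\wedge r'-m]$, the measure $\nu$ has density $b(1+o(1))e^{n(r-t)}$, where $o(1)\to0$ as $m\to\infty$, uniformly in $r,r',t$.
\end{lemma}

\begin{proof}
We may assume $r'>0$. Let $\theta$ be the angle between $x$ and $x'$ at $o$, and let $t=(x|x')$. The law of cosines reads
\[
\sin^2\frac\theta2=\frac{\sinh(r-t)\sinh(r'-t)}{\sinh r\,\sinh r'}\le e^{-2t}.
\]
The surface element is $b\sinh^n(r)\sin^{n-1}(\theta)\dd\theta$, which gives the first claim. Logarithmic differentiation gives $-\mathrm d\theta/\mathrm dt=\tan(\theta/2)(\coth(r-t)+\coth(r'-t))$. On the stated interval, both $\theta$ and $-\mathrm d\theta/\mathrm dt$ are therefore $2e^{-t}(1+o(1))$. This gives the second claim.
\end{proof}

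\section{Branch points in hyperplane tessellations}\label{sec:radius}

We derive Theorem~\ref{thm:radius} from two lemmas, which are proved at the end of the section. Write $p(r)=\P(\rho>r)$. Since $\C$ is open and convex, $\{\rho>r\}=\{Z_r>0\}$. By \eqref{crofton},
\begin{equation}\label{mean}
\E Z_r=\omega_d\sinh^n(r)\,e^{-\gamma r}=a(1-e^{-2r})^ne^{-\eps r}.
\end{equation}
For $\bx=(x_1,\dots,x_k)$ define
\[
\tau(\bx):=\P(x_1,\dots,x_k\in\C)=e^{-\gamma\mu(\W_{x_1}\cup\dots\cup\W_{x_k})},\qquad
g_{ij}:=(x_i|x_j),\qquad s_j:=\max_{i<j}g_{ij},
\]
with $s_1:=0$. Note that $g_{jj}=|x_j|$. One should picture $\bigcup_j[o,x_j]$ as a tree to which $x_j$ contributes a branch from height $s_j$ to height $g_{jj}$. We say that $x$ {\bf branches off} $[o,x_j]$ if
\[
|(x|x_i)-(x|x_j)\wedge g_{ij}|\le c_0\qquad\text{for all }i\le k.
\]
The first lemma says that, asymptotically, a further point of the cell attaches to this tree at rate $b$ per unit length. Integrals $\int_s^{s'}$ with $s'<s$ are zero by convention.

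\begin{lemma}[Adding one point]\label{lem:branch}
For each $k$ there is a function $\psi_k$ with $\psi_k(m)\to0$ as $m\to\infty$ such that the following holds for all $\bx\in(\H^d)^k$, $r>0$, $\zeta\ge0$ and $m>2c_0+1$. Let $F\colon S_r\to[-1,1]$ and $f_1,\dots,f_k\colon[0,r]\to[-1,1]$ be measurable. Suppose that $|F(x)-f_j((x|x_j))|\le\zeta$ whenever $x$ branches off $[o,x_j]$. Then
\[
\bigg|\int_{S_r}\frac{\tau(\bx,x)}{\tau(\bx)}F(x)\dd x-b\sum_{j=1}^k\int_{s_j}^{r\wedge g_{jj}}f_j(t)e^{-\eps(r-t)}\dd t\bigg|
\le C_k\Big[(\zeta+\psi_k(m))L(r)+m(1\vee e^{-\eps r})\Big].
\]
\end{lemma}

\begin{proposition}[Moments of sections]\label{prop:mom}
As $R\to\infty$ and $\eps\to0$, for every $k\ge1$,
\[
\E Z_R^k\sim ae^{-\eps R}\,k!\,\big(bL(R)/2\big)^{k-1}.
\]
\end{proposition}

\begin{proof}
We have $L(R)\ge e^{-1}(R\wedge|\eps|^{-1})(1\vee e^{-\eps R})$, so $1\vee e^{-\eps R}=o(L(R))$. The function $y(t)=L(R-t)/L(R)$ thus maps $[0,R]$ onto $[0,1]$ with Lipschitz constant $o(1)$. For points of $S_R$ put $y_j=y(s_j)$; in particular $y_1=1$.

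If $x_{k+1}$ branches off $[o,x_j]$, then $|s_{k+1}-(x_{k+1}|x_j)|\le c_0$. Apply Lemma~\ref{lem:branch}, letting $m\to\infty$ after $R\to\infty$. For continuous $\Phi$ on $[0,1]^{k+1}$ we obtain, uniformly in $\bx\in S_R^k$,
\[
\frac1{bL(R)}\int_{S_R}\frac{\tau(\bx,x_{k+1})}{\tau(\bx)}\Phi(y_1,\dots,y_{k+1})\dd x_{k+1}
=\sum_{j=1}^k\int_0^{y_j}\Phi(y_1,\dots,y_k,y)\dd y+o(1).
\]
The main term on the right is continuous in $(y_1,\dots,y_k)$, so we can iterate. As $\E Z_R^k=\int_{S_R^k}\tau$, this gives
\[
\frac{\E Z_R^k}{(bL(R))^{k-1}\,\E Z_R}\longrightarrow\int_{[0,1]^{k-1}}\prod_{l=2}^k\#\{j<l:y_j>y_l\}\dd y_2\cdots\mathrm dy_k .
\]
The factors are the successive relative ranks of independent uniform variables. They are therefore independent, and the $l$-th one is uniform on $\{1,\dots,l-1\}$, with mean $l/2$. The integral equals $k!/2^{k-1}$, and \eqref{mean} completes the proof.
\end{proof}

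Let $Y=2Z_R/(bL(R))$. Then $\E Y\sim\kappa e^{-\eps R}/L(R)=q(R)$, and the $k$-th moment of the size-biased law of $Y$ tends to $(k+1)!$. These are the moments of the law $ue^{-u}\dd u$, and they determine it. Consequently, for fixed $y>0$, as $R\to\infty$ and $\eps\to0$,
\begin{equation}\label{tail}
\P(Y>y)\sim e^{-y}q(R),\qquad \frac{\E[Y;Y\le y]}{\E Y}\longrightarrow\int_0^yue^{-u}\dd u .
\end{equation}
Moments cannot detect cells that are long but have very small sections. The second lemma rules these out.

\begin{lemma}[Long cells have large sections]\label{lem:small}
For every $\delta>0$ there are $y,t_0,\eps_0>0$ such that, for all $t\ge t_0$, $|\eps|\le\eps_0$ and $\ell\ge3$,
\[
\P\big(\rho>t+\ell+2,\ Z_t\le yL(t)\big)\le\delta e^{-\eps t}p(\ell).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Letting $y\downarrow0$ in \eqref{tail} gives $\liminf p(R)/q(R)\ge1$. We turn to the upper bound.

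\smallskip
{\noindent\em An a priori estimate.} Use Lemma~\ref{lem:small} with $\delta=1/(4e)$, $t=r-2$ and $\ell=r$. Together with Markov's inequality and \eqref{mean}, it gives
\[
p(2r)\le\P\big(Z_{r-2}>yL(r-2)\big)+\tfrac14p(r)\le\frac Cr+\tfrac14p(r)
\]
for $|\eps|\le\eps_0$ and $t_0+3\le r\le1/|\eps|$. Hence $2rp(2r)\le2C+\frac12rp(r)$ in this range. Since $rp(r)\le r$ for small $r$, iteration yields
\begin{equation}\label{apriori}
p(r)\le C/r\qquad\text{for }|\eps|\le\eps_0\text{ and }r\le1/|\eps|.
\end{equation}

{\noindent\em The case $\eps R\ge-K$ for a constant $K>0$.} Fix $\beta\in(0,\frac12)$ and $\delta>0$. Put $R_*=R\wedge|\eps|^{-1}$, $\ell=\beta R_*$ and $t=R-\ell-2$. Note that $L(t)\le e^KR_*$. By Lemma~\ref{lem:small}, \eqref{tail} and \eqref{apriori},
\[
p(R)\le\P(Z_t>yL(t))+\frac{C\delta e^{-\eps t}}{\beta R_*}\le\Big(1+o(1)+\frac{Ce^K\delta}\beta\Big)q(t).
\]
A linear change of variables in the integral defining $q$ shows that
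\[
\frac{q(t)}{q(R)}\le\frac Rt\,e^{|\eps|(R-t)}\le\frac{e^\beta}{1-\beta}+o(1).
\]
Letting $\delta\downarrow0$ and then $\beta\downarrow0$ gives $\limsup p(R)/q(R)\le1$.

\smallskip
{\noindent\em The case $\eps R\to-\infty$.} Here $q(R)\sim\kappa|\eps|$. For fixed $K$, the previous case shows that eventually $p(R)\le p(K/|\eps|)\sim\kappa|\eps|/(1-e^{-K})$. Now let $K\to\infty$.

\smallskip
Every sequence has a subsequence falling under one of the two cases, so \eqref{main} holds. The exponential limit follows from \eqref{main} and \eqref{tail}. Finally, for $\gamma<\gamma_c$ choose $R\ge\eps^{-2}$ so large that $p(R)-\P(\rho=\infty)\le\eps^2$. Then \eqref{main} gives $\P(\rho=\infty)\sim\kappa|\eps|$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:branch}}

For $x\in S_r$ we have
\[
\frac{\tau(\bx,x)}{\tau(\bx)}=e^{-\gamma(r-\Delta(x))},\qquad\Delta(x):=\mu\Big(\W_x\cap\bigcup_i\W_{x_i}\Big),
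\]
and, for every $j$,
\begin{equation}\label{delta}
0\le\Delta(x)-(x|x_j)\le\sum_{i\ne j}\mu\big((\W_x\cap\W_{x_i})\setminus\W_{x_j}\big).
\end{equation}
Let $Q=\{0,r\}\cup\{g_{ij}:i,j\le k\}$. Let $I_j$ be the set of $t\in[s_j,r\wedge g_{jj}]$ at distance at least $m$ from $Q$, and let $U_j=\{x\in S_r:(x|x_j)\in I_j\}$.

\smallskip
{\noindent\em The sets $U_j$.} Let $x\in U_j$ and $t=(x|x_j)$. Since $|t-g_{ij}|\ge m>c_0$ for all $i$, Lemma~\ref{lem:four}(i) shows that $x$ branches off $[o,x_j]$. For $i<j$ we have $t\ge g_{ij}$, so $|(x|x_i)-g_{ij}|\le c_0$ and $x\notin U_i$. The sets $U_j$ are thus disjoint.

Moreover, $t\vee g_{ij}\ge t\wedge g_{ij}+m\ge(x|x_i)+m-c_0$. By Lemma~\ref{lem:four}(ii) and \eqref{delta}, we get $0\le\Delta(x)-t\le k\phi(m-c_0)$. Lemma~\ref{lem:area} now shows that the integral over $U_j$ differs from
\[
b\int_{I_j}f_j(t)e^{-\eps(r-t)}\dd t
\]
by at most $C_k(\zeta+\psi_k(m))L(r)$, for a suitable $\psi_k$. The set $[s_j,r\wedge g_{jj}]\setminus I_j$ has length at most $C_km$. Adding it to the domain of integration changes the last integral by at most $C_km(1\vee e^{-\eps r})$.

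\smallskip
{\noindent\em The rest of the sphere.} For $x\in S_r$ let $t^*=\max_i(x|x_i)=(x|x_l)$. We claim that $x\in\bigcup_jU_j$ if $t^*$ has distance at least $m+c_0$ from $Q$.

Indeed, in that case $g_{ll}>t^*$. Let $j$ be the least index with $g_{jl}>t^*$, and let $t=(x|x_j)$. Lemma~\ref{lem:four}(i) gives $t\in[t^*-c_0,t^*]$, so $t$ has distance at least $m$ from $Q$. For $i<j$ we have $g_{il}\le t^*-m-c_0$, whereas $g_{jl}\ge t^*+m+c_0$. By Lemma~\ref{lem:four}(i) again, $g_{ij}\le g_{il}+c_0\le t^*-m\le t$. Hence $s_j\le t\le r\wedge g_{jj}$, and $x\in U_j$.

Outside $\bigcup_jU_j$, the value $t^*$ therefore lies in one of at most $C_km$ intervals $[u,u+1)$ with $0\le u\le r$. By Lemma~\ref{lem:area}, each of them corresponds to a set of area at most $C_ke^{n(r-u)}$. By \eqref{delta} with $j=l$ and Lemma~\ref{lem:four}(ii), $\Delta(x)\le t^*+kc_0$. Each interval thus contributes at most $C_ke^{-\eps(r-u)}\le C_k(1\vee e^{-\eps r})$. \qed

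\subsection{Proof of Lemma~\ref{lem:small}}\label{sec:net}

For $t\ge3$, let $\Sigma_t$ be a maximal subset of $S_t$ with mutual distances at least $1$. The balls $B(z,1)$, $z\in\Sigma_t$, cover $S_t$, the balls $B(z,2)$ have bounded overlap, and $\#\Sigma_t\le Ce^{nt}$. Fix $\eta>0$. We call $z\in\Sigma_t$
\begin{itemize}
\item {\bf reached} if $\C$ meets $B(z,1)$;
\item {\bf thin} if some cell meets $B(z,1)$ and has volume less than $\eta$ inside $B(z,2)$.
\end{itemize}
Both events belong to the $\sigma$-field $\mathcal F_{t+2}$ generated by the hyperplanes meeting $B_{t+2}$.

By convexity, being thin depends only on the hyperplanes meeting $B(z,2)$, and it is an increasing event. Its probability is therefore at most its value $\iota(\eta)$ at intensity $n+\frac12$. Only finitely many cells meet $B(z,2)$, and they are open, so $\iota(\eta)\to0$ as $\eta\downarrow0$.

If $z$ is reached, then $\xi_\gamma$ has no hyperplane that meets $[o,z]$ and misses $B(z,2)$. The latter event has probability at most $Ce^{-\gamma t}$ and is independent of thinness. Hence
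\begin{equation}\label{thin}
\E\,\#\{z\in\Sigma_t:z\text{ is reached and thin}\}\le C\iota(\eta)e^{-\eps t}.
\end{equation}
Since $\C$ is star-shaped about $o$, the ratio $Z_r/\sinh^nr$ is non-increasing. Hence
\begin{equation}\label{thick}
\#\{z\in\Sigma_t:z\text{ is reached and not thin}\}\le C\eta^{-1}\vol(\C\cap B_{t+2}\setminus B_{t-2})\le C\eta^{-1}Z_{t-2}.
\end{equation}

For $\ell\ge3$, let $T_z$ be the set of $x\in S_{t+\ell}$ such that $[o,x]$ crosses $S_t$ inside $B(z,1)$. Let $D_z(\ell)$ be the event that $\C$ meets $T_z$. We claim that
\begin{equation}\label{future}
\P(D_z(\ell)\mid\mathcal F_{t+2})\le Cp(\ell)\,\mathbf 1\{z\text{ is reached}\}.
\end{equation}
Let $G$ be the event that, for some $x\in T_z$, every hyperplane of $\xi_\gamma$ meeting $[o,x]$ also meets $B_{t+2}$. It depends only on the hyperplanes missing $B_{t+2}$, so it is independent of $\mathcal F_{t+2}$. Also $D_z(\ell)\subset G\cap\{z\text{ is reached}\}$. It remains to show that $\P(G)\le Cp(\ell)$.

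Let $E\in\mathcal F_{t+2}$ be the event that no hyperplane of $\xi_\gamma$ meets both $B_{t+2}$ and $B(z,4)$. Then $\P(E)\ge c$. On $G\cap E$, take $x$ as in the definition of $G$, and let $x'$ be the point of $[o,x]$ on $S_{t+2}$. The segment $[z,x']$ lies in $B_{t+2}\cap B(z,4)$, so no hyperplane meets it. A hyperplane meeting $[x',x]$ would meet $B_{t+2}$. By Lemma~\ref{lem:geom}(i) it would then meet $B(x',1)\subset B(z,4)$, which is excluded. So $x$ and $z$ lie in the same cell, and $\dist(x,z)\ge\ell$. By invariance, $\P(G)\P(E)\le p(\ell)$, which proves \eqref{future}.

The event $\{\rho>t+\ell\}$ is the union of the events $D_z(\ell)$, $z\in\Sigma_t$. Combining \eqref{thin}--\eqref{future}, with $t+2$ in place of $t$, we obtain
\[
\P\big(\rho>t+\ell+2,\ Z_t\le yL(t)\big)\le Cp(\ell)\Big(\iota(\eta)e^{-\eps t}+\eta^{-1}\E\big[Z_t;Z_t\le yL(t)\big]\Big).
\]
First choose $\eta$ with $C\iota(\eta)\le\delta/2$. By \eqref{mean} and the second part of \eqref{tail}, we can then choose $y,t_0,\eps_0$ so that $C\eta^{-1}\E[Z_t;Z_t\le yL(t)]\le\frac\delta2e^{-\eps t}$ for $t\ge t_0$ and $|\eps|\le\eps_0$. \qed

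\section{Convergence to the continuum random tree}\label{sec:crt}

We now let $R\to\infty$ with $\eps R\to\lambda$, fix $h<\infty$, and write $\N=\N_\lambda^h$. Constants may depend on $\lambda$ and $h$. For a space in $\mathbb X$, let $M$ be its total mass. For a continuous function $\Phi$ of $k\times k$ matrices, let $\langle\Phi\rangle$ be the mean of $\Phi$ at the matrix of Gromov products, based at the root, of $k$ independent points drawn from the normalized measure. Under $\E$ these quantities refer to $X_R^h$, and under $\N$ they refer to $\mathcal T_e$.

\subsection{Finite subtrees}

Let $\Pi_k$ be the following measure on rooted binary trees with $k$ labelled leaves, whose root has degree one. Sum over all shapes, put Lebesgue measure on the $2k-1$ edge lengths, and restrict to trees of height at most $h$. We identify such a tree with the matrix $g$ of Gromov products of its leaves, and write $\len$ for its total length.

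Let $g\oplus(j,t,r)$ be the symmetric matrix obtained from $g$ by appending the row $(t\wedge g_{1j},\dots,t\wedge g_{kj},r)$. It describes a new leaf of height $r$, attached at height $t$ to the path from the root to leaf $j$. Every tree with $k+1$ leaves arises by attaching the last leaf to a unique point of a tree with $k$ leaves. Splitting an edge at a point chosen according to length preserves Lebesgue measure on the edge lengths. Hence $\Pi_1$ is Lebesgue measure on $[0,h]$, and
\begin{equation}\label{rec}
\Pi_{k+1}(\Phi)=\int\Pi_k(\mathrm dg)\int_0^h\mathrm dr\sum_{j=1}^k\int_{s_j(g)}^{r\wedge g_{jj}}\Phi(g\oplus(j,t,r))\dd t .
\end{equation}
This is the line-breaking construction of \cite{Ald}.

\begin{proposition}[Moments]\label{prop:vol}
For every $k\ge1$ and every continuous $\Phi$,
\[
R\,\E[M^k\langle\Phi\rangle]\longrightarrow2\kappa\,4^{k-1}\,\Pi_k(e^{-\lambda\len}\Phi)=\kappa\,\N[M^k\langle\Phi\rangle].
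\]
\end{proposition}

\begin{proof}
Let $g(\bx)$ be the matrix of Gromov products of $\bx\in B_{hR}^k$, and put $g=g(\bx)/R$. Apply Lemma~\ref{lem:branch} on each sphere of radius at most $hR$ and integrate over the radius. For continuous $\Phi$ we get, uniformly in $\bx$,
\[
\frac1{R^2}\int_{B_{hR}}\frac{\tau(\bx,x)}{\tau(\bx)}\,\Phi\Big(\frac{g(\bx,x)}R\Big)\dd x
=b\int_0^h\mathrm dr\sum_{j=1}^k\int_{s_j(g)}^{r\wedge g_{jj}}e^{-\lambda(r-t)}\Phi(g\oplus(j,t,r))\dd t+o(1).
\]
The main term is a continuous function of $g$ on the compact set of symmetric matrices with entries in $[0,h]$. The new branch has length $r-t$. Starting from \eqref{mean} and using \eqref{rec}, induction on $k$ gives
\[
R^{1-2k}\int_{B_{hR}^k}\tau(\bx)\,\Phi(g(\bx)/R)\dd\bx\longrightarrow ab^{k-1}\,\Pi_k(e^{-\lambda\len}\Phi).
\]
Multiplying by $(4/b)^k$ proves the convergence.

For the identity, we repeat the computation in \cite{LG} with drift and reflection. The diffusion has scale function $\varsigma(x)=\int_0^xe^{\lambda u}\dd u$ and speed density $2e^{-\lambda x}$. When it is killed at a level $m$, its Green density is
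\[
G_m(x,y)=2e^{-\lambda y}\big(\varsigma(x\wedge y)-\varsigma(m)\big),\qquad x,y\in(m,h].
\]
Start it from $x$ and stop it at $0$. The mean occupation measure of the pair formed by its running minimum and its position then has density $-\partial_mG_m(x,y)=2e^{-\lambda(y-m)}$ on $\{0<m<x\wedge y\}$. By \eqref{norm}, the occupation density of $e$ under $\N$ is $G_0(y,y)/\varsigma(y)=2e^{-\lambda y}$.

Now take $0<t_1<\dots<t_k<\sigma$ according to Lebesgue measure, and put $y_i=e(t_i)$ and $m_i=\min_{[t_i,t_{i+1}]}e$. By the Markov property under $\N$, these variables have density
\[
2^k\exp\Big(-\lambda\Big(\sum_{i\le k}y_i-\sum_{i<k}m_i\Big)\Big)\qquad\text{on }\{0<m_i<y_i\wedge y_{i+1},\ y_i<h\}.
\]
They are the heights of the leaves and branch points of a plane binary tree of length $\sum y_i-\sum m_i$. For each shape, the passage from heights to edge lengths is linear and preserves volume. Each labelled shape has $2^{k-1}$ plane orderings. Hence $\N[M^k\langle\Phi\rangle]=2^k2^{k-1}\Pi_k(e^{-\lambda\len}\Phi)$.
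\end{proof}

\subsection{Lower mass bound}

Proposition~\ref{prop:vol} does not see long branches that carry negligible volume. The next lemma shows that there are none.

\begin{lemma}\label{lem:mass}
Fix $\delta\in(0,h)$ and put $\ell=\delta R$. Then
\begin{gather}
\chi(v):=\limsup_{R\to\infty}R\,\P\big(\rho>\ell,\ \vol(\C\cap B_\ell)\le vR^2\big)\longrightarrow0\qquad\text{as }v\downarrow0,\label{root}\\
\lim_{v\downarrow0}\limsup_{R\to\infty}R\,\P\Big(\rho>\ell,\ \exists x\in\overline\C\cap B_{hR}:\ \vol\big(\C\cap B_{hR}\cap B(x,5\ell)\big)\le vR^2\Big)=0.\label{global}
\end{gather}
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\delta$. If $\vol(\C\cap B_\ell)\le vR^2$, then $Z_t\le8vR/\delta$ for at least half of the values $t\in[\ell/4,\ell/2]$. The probability in \eqref{root} is thus at most
\[
2\sup_{t\in[\ell/4,\ell/2]}\P(\rho>\ell,\ Z_t\le8vR/\delta).
\]
For these $t$ we have $L(t)\ge cR$ and $e^{-\eps t}\le C$, and Theorem~\ref{thm:radius} gives $p(\ell-t-2)\le C/R$. So \eqref{root} follows from Lemma~\ref{lem:small}.

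In \eqref{global}, points with $|x|\le3\ell$ are covered by \eqref{root}, because $B_\ell\subset B(x,5\ell)$. Suppose that the event holds with $|x|>3\ell$. Choose $t\in\{\ell,2\ell,\dots\}$ with $t+2\ell<|x|\le t+3\ell$; there are at most $h/\delta$ possible values. In the notation of Section~\ref{sec:net}, choose $z\in\Sigma_t$ such that $[o,x]$ crosses $S_t$ inside $B(z,1)$. Then $D_z(2\ell)$ occurs. For large $R$ we also have $B(z,\ell+2)\subset B_{hR}\cap B(x,5\ell)$.

By \eqref{thin} and \eqref{future}, the probability that $D_z(2\ell)$ occurs for some thin $z\in\Sigma_t$ is at most $C\iota(\eta)/R$.

If $z$ is not thin, then $\C\cap B(z,2)$ has volume at least $\eta$. Each of its points $w$ satisfies the following event $J_w$:
\begin{quote}
$w\in\C$, $\vol(\C\cap B(w,\ell))\le vR^2$, and there is $x'\in\C$ such that $\dist(w,x')>\ell$ and $[o,x']$ meets $B(w,3)$.
\end{quote}
By Markov's inequality, this case has probability at most $\eta^{-1}\int_{B_{t+2}\setminus B_{t-2}}\P(J_w)\dd w$.

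To estimate $\P(J_w)$, split $\xi_\gamma$ into the independent processes $\xi''=\xi_\gamma\cap\W_w$ and $\xi'=\xi_\gamma\setminus\W_w$. Let $J_w'$ be the event $J_w$ for the process $\xi'$. Then $\P(J_w)=e^{-\gamma|w|}\P(J_w')$. Independently of $J'_w$, with probability at least $c$, no hyperplane of $\xi''$ meets $B(w,3)$. If both events occur, then no hyperplane of $\xi''$ meets $[w,x']$, by Lemma~\ref{lem:geom}(iii). The $\xi_\gamma$-cell of $w$ then contains $x'$. It is also contained in the $\xi'$-cell of $w$, so its volume in $B(w,\ell)$ is at most $vR^2$. By invariance,
\[
c\,\P(J_w')\le\P\big(\rho>\ell,\ \vol(\C\cap B_\ell)\le vR^2\big).
\]
The integral of $e^{-\gamma|w|}$ over $B_{t+2}\setminus B_{t-2}$ is at most $C$. Summing over $t$, we find that the limit superior in \eqref{global} is at most $\chi(v)+C\iota(\eta)+C\eta^{-1}\chi(v)$. Let $v\downarrow0$ and then $\eta\downarrow0$.
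\end{proof}

\subsection{Proofs of Theorem~\ref{thm:crt} and its corollaries}

We use two standard facts. First, a subset of $\mathbb X$ is relatively compact if the diameters, the masses and, for each $\delta>0$, the $\delta$-covering numbers are bounded on it \cite{ADH}. Second, the law of a random element of $\mathbb X$ whose measure has full support is determined by the joint law of its mass and of the distances between the root and an i.i.d.\ sample of points \cite{GPW,ALW}.

\begin{proof}[Proof of Theorem~\ref{thm:crt}]
Let $h<\infty$ and let $\Phi\ge0$ be a continuous function of $k\times k$ matrices. We may also regard $\Phi$ as a function of the upper left block of larger matrices. By Proposition~\ref{prop:vol}, all moments of the finite measure $R\,\E[M^k\langle\Phi\rangle;M\in\cdot\,]$ therefore converge to those of $\kappa\N[M^k\langle\Phi\rangle;M\in\cdot\,]$. By \eqref{rec}, $\N[M^l]\le C^ll!$ for all $l\ge1$, so the limit is determined by its moments and the measures converge weakly.

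Fix $v_0>0$ with $\N(M=v_0)=0$ and $\N(M>v_0)>0$. For bounded continuous $f$ we obtain
\begin{equation}\label{gw}
R\,\E[f(M)\langle\Phi\rangle;M>v_0]\longrightarrow\kappa\,\N[f(M)\langle\Phi\rangle;M>v_0].
\end{equation}
In particular, $\P(M>v_0)$ has order $1/R$, and $M$ is tight given $M>v_0$.

Condition on $M>v_0$ and let $\delta\in(0,h)$. By \eqref{global}, for small $v$ and large $R$, with probability arbitrarily close to one, all closed balls of radius $5\delta$ in $X_R^h$ have mass at least $v$. (If $\rho\le\delta R$, these balls are the whole space.) This property is closed in $\mathbb X$, and it bounds the $10\delta$-covering number by $M/v$. The conditional laws are therefore tight, and every subsequential limit has full support. The measure on $\mathcal T_e$ has full support too. So \eqref{gw} identifies the limit, and
\[
R\,\E[\Psi(X_R^h);M>v_0]\longrightarrow\kappa\,\N[\Psi(\mathcal T_e);M>v_0].
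\]
There is $\delta\in(0,h)$ such that $\Psi$ vanishes on spaces whose height and mass are both at most $\delta$. For $v_0\le\delta$, the omitted terms are bounded by constant multiples of $R\,\P(\rho>\delta R,M\le v_0)$ and $\N(\sup e>\delta,M\le v_0)$. By \eqref{root} and dominated convergence, they are negligible as $v_0\downarrow0$. This proves the theorem for $h<\infty$.

Now let $\gamma\ge\gamma_c$, so that $\lambda\ge0$. By Theorem~\ref{thm:radius} and monotonicity in $\gamma$, the cell is bounded almost surely, and $X_R^h=X_R^\infty$ outside an event of probability at most $C_0/(hR)$, where $C_0$ depends only on $d$. The measures $\N_\lambda^h$ and $\N_\lambda^\infty$ agree on $\{\sup e<h\}$. By \eqref{norm}, both give mass at most $1/h$ to the complement. Let $h\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:vol} and~\ref{cor:typ}]
Apply Theorem~\ref{thm:crt} with $\gamma=\gamma_c$, $h=\infty$ and $R=2\sqrt{v/b}$, so that $M=V/v$. With the normalization \eqref{norm}, It\^o's description of the excursion measure (see \cite{LG}) says that $\N_0^\infty(\sigma>s)=\sqrt{2/(\pi s)}$. It also says that, given $\sigma$, the path $\sigma^{-1/2}e(\sigma\,\cdot)$ has the law of $\mathbf e$. Hence
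\[
\P(V>v)\sim\frac\kappa R\sqrt{\frac2\pi}=\kappa\sqrt{\frac b{2\pi v}} .
\]
Dividing distances in $X_R^\infty$ by $\sqrt M/2$ and the measure by $M$ gives the space in Corollary~\ref{cor:vol}. Given $V>v$, this space and $V/v$ thus converge jointly to the CRT and an independent variable $\Theta$ with $\P(\Theta>s)=s^{-1/2}$ for $s\ge1$. This proves Corollary~\ref{cor:vol}, for both conditionings.

By \eqref{typ}, passing to the typical cell amounts to reweighting by $1/(DV)$. On $\{V>v\}$, the weight $v/V$ is a bounded continuous function of $V/v$, so the limiting shape is unchanged. Since $\E[1/\Theta]=1/3$, we get $\P(\vol(\C^{\rm typ})>v)\sim\P(V>v)/(3Dv)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ADH} R.~Abraham, J.-F.~Delmas and P.~Hoscheit. A note on the Gromov--Hausdorff--Prokhorov distance between (locally) compact metric measure spaces. \emph{Electron. J. Probab.} 18 (2013).
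\bibitem{Ald} D.~Aldous. The continuum random tree III. \emph{Ann. Probab.} 21 (1993), 248--289.
\bibitem{AC} E.~Archer and D.~A.~Croydon. Scaling limit of critical percolation clusters on hyperbolic random half-planar triangulations and the associated random walks. arXiv:2311.11993.
\bibitem{ALW} S.~Athreya, W.~L\"ohr and A.~Winter. The gap between Gromov-vague and Gromov--Hausdorff-vague topology. \emph{Stochastic Process. Appl.} 126 (2016), 2527--2553.
\bibitem{BJST} I.~Benjamini, J.~Jonasson, O.~Schramm and J.~Tykesson. Visibility to infinity in the hyperbolic plane, despite obstacles. \emph{ALEA} 6 (2009), 323--342.
\bibitem{BJT} E.~I.~Broman, J.~Jonasson and J.~Tykesson. The existence phase transition for two Poisson random fractal models. arXiv:2004.00393.
\bibitem{BGR} T.~B\"uhler, A.~Gusakova and K.~Recke. Critical Poisson hyperplane percolation in hyperbolic space has no unbounded cells. arXiv preprint, December 2025.
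\bibitem{BT} T.~B\"uhler and C.~Th\"ale. The volume of hyperbolic Poisson zero cells: critical divergence and exact second moment. arXiv:2604.05760.
\bibitem{FR} F.~Foutel-Rodier. Vague convergence and method of moments for random metric measure spaces. arXiv:2402.05097.
\bibitem{GKT22} T.~Godland, Z.~Kabluchko and C.~Th\"ale. Beta-star polytopes and hyperbolic stochastic geometry. \emph{Adv. Math.} 404 (2022), 108382.
\bibitem{GPW} A.~Greven, P.~Pfaffelhuber and A.~Winter. Convergence in distribution of random metric measure spaces ($\Lambda$-coalescent measure trees). \emph{Probab. Theory Related Fields} 145 (2009), 285--322.
\bibitem{GKT26} A.~Gusakova, Z.~Kabluchko and C.~Th\"ale. Poisson hyperplanes in constant curvature spaces. arXiv:2611.37145.
\bibitem{HH} R.~van der Hofstad and M.~Holmes. The survival probability and $r$-point functions in high dimensions. \emph{Ann. of Math.} 178 (2013), 665--685.
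\bibitem{HRS} D.~Hug, M.~Reitzner and R.~Schneider. The limit shape of the zero cell in a stationary Poisson hyperplane tessellation. \emph{Ann. Probab.} 32 (2004), 1140--1167.
\bibitem{KN} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009), 635--654.
\bibitem{LG} J.-F.~Le Gall. Random trees and applications. \emph{Probab. Surv.} 2 (2005), 245--311.
\bibitem{PB} S.~Porret-Blanc. Sur le caract\`ere born\'e de la cellule de Crofton des mosa\"iques de g\'eod\'esiques dans le plan hyperbolique. \emph{C. R. Acad. Sci. Paris, Ser. I} 344 (2007), 477--481.
\bibitem{TC} J.~Tykesson and P.~Calka. Asymptotics of visibility in the hyperbolic plane. \emph{Adv. in Appl. Probab.} 45 (2013), 332--350.
\bibitem{Zhou} Y.~Zhou. The higher-dimensional Shepp problem: an exact criterion for random ball coverings of tori. arXiv:2609.02156.
\end{thebibliography}

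\end{document}
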